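\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Hypoellipticity and change of sign]{On the hypoellipticity of second order operators whose characteristic form changes sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

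\begin{abstract}
We characterize hypoellipticity for real second order operators with analytic coefficients and no totally degenerate point, in every dimension $n\geq2$. The answer was known when the characteristic form has a fixed sign, and for a class of operators in the plane. In general it consists of semidefiniteness, the bracket condition, and two conditions at the regular points of the set across which the form changes sign. This set may be singular, and the drift may be tangent to it. Sufficiency is deduced from a theorem for $C^\infty$ coefficients, which is proved by a maximum principle on a space of polynomial curves.
\end{abstract}
\maketitle

\section{Introduction}\label{secIntro}

Let $\Omega\subset\R^n$ be open, with $n\geq2$. This paper is concerned with the hypoellipticity of the operators
\begin{equation}\label{eqP}
P=\sum_{i,j=1}^n\partial_i\bigl(a^{ij}\partial_j\bigr)+X_0+c,
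\end{equation}
where
\begin{itemize}
\item $a=(a^{ij})$ is a smooth real symmetric matrix, on whose sign nothing is assumed;
\item $X_0$, the \textit{drift}, is a smooth real vector field;
\item $c$ is a smooth function, possibly complex-valued.
\end{itemize}
Hypoellipticity means that a distribution $u$ is smooth on every open set on which $Pu$ is smooth. Put $X_i=\sum_ja^{ij}\partial_j$ for $1\leq i\leq n$. A point is \textit{totally degenerate} if $X_0,\ldots,X_n$ all vanish there. The \textit{bracket condition} is the requirement that these fields and their iterated commutators span $\R^n$ at each point.

H\"ormander \cite{H1} showed that if $P$ is hypoelliptic then $a(x)$ is semidefinite for each $x$, and he proved the hypoellipticity of sums of squares under a bracket condition. Ole\u\i nik and Radkevi\v c \cite{OR} (see also \cite[Section 22.2]{H2}) proved that
\begin{equation}\label{eqOR}
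a\geq0\ \text{ and the bracket condition imply that $P$ is hypoelliptic.}
\end{equation}
If $a\geq0$, the coefficients are analytic and no point is totally degenerate, the bracket condition is also necessary (Derridj \cite{D}, and \cite{OR}). This does not classify the hypoelliptic operators \eqref{eqP}, because the sign of $a(x)$ may depend on $x$. Indeed, Kannai \cite{Ka} found that $\partial_t+t\partial_x^2$ is hypoelliptic, while $\partial_t-t\partial_x^2$ is not.

The case of variable sign was taken up by Zuily \cite{Z} and by Beals and Fefferman \cite{BF}, who gave necessary conditions and, under further assumptions, sufficient ones; see also \cite{HZ,G,A1}. The closest results to ours are due to Akamatsu. In \cite{A2} he characterized the hypoelliptic operators $fX^2+Y+g$ in $\R^2$ with analytic coefficients, when the vector fields $X$ and $Y$ are independent. In \cite{A3} he gave sufficient conditions in $\R^n$ when the principal part is a function times a sum of squares and the sign changes across a smooth hypersurface. To our knowledge, the general problem has remained open.

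We solve it here for analytic coefficients, in the absence of totally degenerate points. The answer involves the following set.

\begin{definition}\label{defS}
Suppose that $a(x)$ is semidefinite for each $x$. We denote by $S$ the set of points in every neighborhood of which $\tr a$ takes both signs. Note that $a=0$ on $S$. When $a$ is analytic, a point of $S$ is called {\rm regular} if near it $S=\{\phi=0\}$ with $\phi$ analytic and $d\phi\neq0$. We always choose the sign of $\phi$ so that $\phi a\geq0$.
\end{definition}

We show that $P$ is hypoelliptic if and only if $a$ is pointwise semidefinite, the bracket condition holds, and near each regular point of $S$
$$\langle a\nabla\phi,\nabla\phi\rangle=O(\phi^2),\qquad X_0\phi\bigl|_S\geq0.$$
Nothing has to be checked at the singular points of $S$. The new part is the sufficiency. The necessary conditions are of the kind found in the works just quoted, and we include proofs in order to have them in exactly this form.

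Our starting point is the work of Federico and Parmeggiani \cite{FP} on the local solvability of operators with principal part $\sum X_j^*fX_j$. Their estimate rests on two facts. Differentiation along the drift produces a term with a sign, because the drift crosses $\{f=0\}$ in a prescribed direction. The errors due to the second order part carry the factor $f$, and so are small near that set. Similar features appear in the Carleman estimate which proves the necessity of $X_0\phi\geq0$, and in the weights in our proof of sufficiency (Lemma \ref{lemWeight}).

For sufficiency one must also control all the derivatives of $u$ up to $S$, without the assumptions of \cite{FP} that $df\neq0$ and that the drift is transversal. We do this by differentiating $u$ along polynomial curves which stay, to high order, on one side of $S$. Along such a curve the matrix $a$ agrees to high order with a nonnegative matrix polynomial in \textit{one} variable, and this is a sum of squares. Hence $P$ lifts to a degenerate elliptic operator on the space of curves, to which the maximum principle applies. The argument is related to Bernstein's method and to Krylov's quasiderivatives \cite{Kr}, and the idea of testing smoothness on curves goes back to Boman \cite{Bo}.

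As for notation, $\|\cdot\|_s$ is the norm of $H^s(\R^n)$, ${}^tP$ is the transpose of $P$, $1_E$ is the indicator function of $E$, and $A:\nabla^2=\sum A^{ij}\partial_i\partial_j$. We identify vector fields with their vectors of coefficients.

The paper is organized as follows. In Section \ref{secSmooth} we prove the sufficient condition for smooth coefficients (Theorem \ref{thmSmooth}), and in Section \ref{secExH} we illustrate it. Section \ref{secAn} contains the characterization for analytic coefficients (Theorem \ref{thmAn}). In Section \ref{secExN} we give examples in which one of its conditions fails.

\section{The smooth case}\label{secSmooth}

Throughout this section $P$ is of the form \eqref{eqP} and satisfies the following hypotheses.
\begin{itemize}
\item[(HS1)] $a=fA$, where $f$ is a smooth real function and $A\geq0$ is a smooth matrix, and there are a smooth real vector field $Z$ and a smooth function $h$ such that
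$$A\nabla f=fZ,\qquad Zf=hf.$$
\item[(HS2)] No integral curve of $X_0$ passes from $\{f>0\}$ to $\{f<0\}$ as its parameter increases.
\item[(HS3)] The bracket condition holds.
\end{itemize}

\begin{remark}
If $A=\sum Y_j\otimes Y_j$, then (HS1) holds as soon as each $Y_jf$ is a smooth multiple of $f$. However, $A$ need not be a sum of squares and may vanish on $S$. No condition is placed on $df$, and $X_0f$ may vanish on $S$.
\end{remark}

\begin{theorem}\label{thmSmooth}
If (HS1), (HS2) and (HS3) hold, then $P$ is hypoelliptic.
\end{theorem}

We first put $P$ in a normal form. Fix $u\in\mathcal D'(\Omega)$ with $g:=Pu$ smooth, and $x_0\in\Omega$. By \eqref{eqOR} applied to $\pm P$, we may assume that $f$ takes both signs in every neighborhood of $x_0$.

The ideal generated by $f,X_0f,X_0^2f,\ldots$ is stable under $X_0$ and contains the coefficients of $X_1,\ldots,X_n$. It therefore contains those of all the commutators. Since $n\geq2$, (HS3) forces
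\begin{equation}\label{eqType}
X_0^mf(x_0)\neq0
\end{equation}
for some $m\geq1$, which we take minimal. In particular $X_0(x_0)\neq0$. Choose coordinates $x=(t,x')$ with $x_0=0$ and $X_0=\partial_t$, and let $\ee=(1,0,\ldots,0)$. If $J\,dx$ is the old Lebesgue measure, then
\begin{equation}\label{eqNormal}
P=f\cB+\partial_t+c,\qquad \cB=\dv(A\nabla\,\cdot\,)+Z'=A:\nabla^2+B\cdot\nabla,
\end{equation}
where $Z'=Z+A\nabla\log J$. Call a vector field $V$ \textit{tangent} if $|Vf|\leq C|f|$. By (HS1), $Z'$ and the columns of $A$ are tangent, $|\cB f|\leq C|f|$, and $\langle A\nabla f,\nabla f\rangle\leq Cf^2$. Thus $\cB\log|f|$ is bounded on $\{f\neq0\}$.

If $m$ were even, (HS2) would give $f$ a fixed sign near $0$. So $m$ is odd, and $\partial_t^mf(0)>0$ by (HS2). Choose boxes
$$Q=\{|t|<2t_0,\ |x'|<2r_0\},\qquad Q'=\{|t|\leq t_0,\ |x'|\leq r_0\}$$
such that $\partial_t^mf>0$ on $\overline Q$ and $f(-t_0/2,x')<0<f(t_0/2,x')$ for $|x'|\leq2r_0$. On each line parallel to $\ee$ the function $f$ has finitely many zeros in $\overline Q$, and it changes sign exactly once, at a point $t=\theta(x')$. The function $\theta$ is continuous and $|\theta|<t_0/2$. The sets
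$$E_\pm=\{x\in\overline Q;\ \pm(t-\theta(x'))\geq0\}$$
are the closures of $\overline Q\cap\{\pm f>0\}$, and $S\cap Q$ is the graph of $\theta$.

We need two properties of $E_\pm$. First, for $x\in E_\pm$ in a fixed compact subset of $Q$ and for small $\tau>0$,
\begin{equation}\label{eqCusp}
x\pm\tau\ee+v\in E_\pm\quad\text{if }|v|\leq c_0\tau^m,
\end{equation}
with $c_0>0$. Indeed, an $m$-th finite difference shows that $\pm f\geq c_1\tau^m$ at some point between $x$ and $x\pm\tau\ee$. The ball of radius $c_0\tau^m$ about that point lies in $E_\pm$, and so do its translates in the direction $\pm\ee$. Second,
\begin{equation}\label{eqTangent}
V1_{E_\pm}=0\ \text{ in }\mathcal D'(Q)\quad\text{for every tangent field }V.
\end{equation}
To see this, let $\kappa$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $\kappa(\pm f/\varepsilon)\to1_{E_\pm}$ and $V\kappa(\pm f/\varepsilon)\to0$, boundedly and almost everywhere.

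By \eqref{eqOR}, $u$ is smooth in $Q\setminus S$. The main step towards the theorem is the next estimate.

\begin{proposition}\label{propKey}
There is a neighborhood $\omega$ of $0$ such that every derivative of $u$ is bounded in $\omega\setminus S$.
\end{proposition}

Its proof uses three lemmas. The first says that the derivatives of $u$ grow at most polynomially at $S$. It is obtained by following the constants in the classical argument of Kohn \cite{Ko} and of \cite{OR}.

\begin{lemma}\label{lemInterior}
For every compact $K\subset\Omega$ and every $k$ there are $C$ and $N$ such that $|\nabla^ku(x)|\leq C\rho^{-N}$ whenever $0<\rho\leq1$, $B(x,\rho)\subset K$, and $f$ does not take both signs in $B(x,\rho)$.
\end{lemma}

\begin{proof}
The statement does not depend on the coordinates, so we use \eqref{eqP}. We may assume $a\geq0$ in the ball, where $u$ is smooth by \eqref{eqOR}. Multiply $a$, $X_0$ and $c$ by a nonnegative cutoff function which is supported in the ball and equals $1$ on $B(x,\rho/2)$, and keep the same notation. All cutoff functions will have derivatives of order $j$ bounded by $C_j\rho^{-j}$. We write $\lesssim$ for an inequality with a constant $C\rho^{-N}$. We write $\Psi^s$ for the operators whose symbols have each $S^s_{1,0}$ seminorm $\lesssim1$. The bounds of the symbolic calculus are multilinear in finitely many seminorms, so the usual rules hold in these classes. For $v\in\mathcal S(\R^n)$ put
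$$\mathcal D=\dv(a\nabla\,\cdot\,),\quad\cE(v)=-(\mathcal Dv,v),\quad\cN_s(v)=\|Pv\|_s+\|v\|_s,$$
and let $\Lambda=(1-\Delta)^{1/2}$.

If $T=T^*\in\Psi^s$, then $[T,[T,\mathcal D]]\in\Psi^{2s}$ and $|\re(TX_0v,Tv)|\lesssim\|v\|_s^2$. Hence
\begin{equation}\label{eqEn}
\cE(Tv)\lesssim|(TPv,Tv)|+\|v\|_s^2.
\end{equation}
It follows that $\cE(Tv)\lesssim\cN_s(v)^2$ for every $T\in\Psi^s$. Let $P_l=(\partial_la):\nabla^2$. We have $\|X_jv\|_0^2\lesssim\cE(v)$ for $j\geq1$. We also have $\|P_lv\|_0^2\lesssim\sum_i\cE(\partial_iv)$ by Ole\u\i nik's inequality \cite[Lemma 1.7.1]{OR}, whose constant is a multiple of $\|a\|_{C^2}$. For $R\in\Psi^\sigma$ one can write $[P,R]=\sum_{j\geq1}R_jX_j+\sum_lR_l'P_l+R_0$ with $R_j,R_0\in\Psi^\sigma$ and $R_l'\in\Psi^{\sigma-1}$. Therefore
\begin{equation}\label{eqComm}
\|[P,R]v\|_{s-\sigma}\lesssim\cN_s(v).
\end{equation}

If $\sigma\geq0$, this gives $\cE(Rv)\lesssim|(PRv,Rv)|+\|Rv\|_0^2\lesssim\cN_0(v)^2+\|Rv\|_\sigma^2$. Writing $X_0=P-\mathcal D-c$ when $j=0$, we obtain
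\begin{equation}\label{eqPair}
|(X_jv,Rv)|\lesssim\cN_0(v)^2+\|Rv\|_\sigma^2,\qquad0\leq j\leq n.
\end{equation}
The choice $R=\Lambda^{-1}X_j$ yields $\|X_jv\|_{-1/2}\lesssim\cN_0(v)$. Suppose now that $Y$ is one of the fields or of their iterated commutators, and that $\|Yv\|_{4\delta-1}\lesssim\cN_0(v)$ with $0<\delta\leq1/8$. With $T=\Lambda^{2\delta-2}[X_j,Y]\in\Psi^{2\delta-1}$, integration by parts gives
\begin{align*}
\|[X_j,Y]v\|_{\delta-1}^2&=([X_j,Y]v,Tv)\\
&\lesssim|(X_jv,T^*Yv)|+|(X_jv,Y^*Tv)|+\|Yv\|_{2\delta-1}\|v\|_0.
\end{align*}
Both $R=T^*Y$ and $R=Y^*T$ belong to $\Psi^{2\delta}$ and satisfy $\|Rv\|_{2\delta}\lesssim\|Yv\|_{4\delta-1}+\|v\|_0$. So \eqref{eqPair} bounds the right-hand side by $\cN_0(v)^2$. By induction and (HS3) there is $\varepsilon>0$, depending only on $P$ and $K$, such that $\|\zeta v\|_\varepsilon\lesssim\cN_0(v)$ for cutoff functions $\zeta$ supported in $B(x,\rho/2)$. Applying this to $\Lambda^sv$ and using \eqref{eqComm}, we get $\|\zeta v\|_{s+\varepsilon}\lesssim\cN_s(v)$.

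Let $\zeta_1,\zeta',\zeta_2$ be real cutoff functions supported in $B(x,\rho/2)$, each equal to $1$ near the support of the preceding one. Let $T=\zeta'\Lambda^s\zeta'$. Then
$$\|[P,\zeta_1]u\|_s\lesssim\cE(T\zeta_2u)^{1/2}+\|\zeta_2u\|_s,\qquad TP\zeta_2u=T\zeta_2g.$$
Hence, by \eqref{eqEn},
$$\|\zeta_1u\|_{s+\varepsilon}\lesssim\cN_s(\zeta_1u)\lesssim\|\zeta_2g\|_s+\|\zeta_2u\|_s.$$
Since $u$ has finite order near $K$, we have $\|\zeta_2u\|_s\lesssim1$ for some fixed negative $s$. Finitely many iterations and Sobolev's inequality finish the proof.
\end{proof}

The substitution $t\mapsto-t$, $P\mapsto-P$, $f\mapsto-f$ preserves our setting and exchanges $E_+$ and $E_-$. It is thus enough to prove Proposition \ref{propKey} in $E_+$. Put
$$r(x)=\dist(x,E_-),\quad d(x)=\dist(x,E_+),\quad\chi=t+t_0-2t_0|x'|^2/r_0^2,$$
$$G=\{x\in Q';\ t>\theta(x'),\ \chi(x)>0\}.$$
In $G$ we have $|x'|<r_0$, $\chi\leq2t_0$ and $0\leq f\leq Cr$. Moreover $r$ has a positive lower bound on $G\cap\{t=t_0\}$.

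\begin{lemma}\label{lemWeight}
For every $N\geq1$ there are $\delta>0$ and a smooth function $\Gamma\geq r^{-N}$ on $G$ such that, for all $\varepsilon>0$, the weight $w=\chi^{-N}+\varepsilon\Gamma$ satisfies
$$(P-c)w\leq-\frac{N}{4t_0}\,w\quad\text{in }G\cap\{r<\delta\chi\}.$$
\end{lemma}

\begin{proof}
In that region $0\leq f\leq C\delta\chi$. So, for small $\delta$,
$$(P-c)\chi^{-N}\leq\bigl(-N\chi^{-1}+C_Nf\chi^{-2}\bigr)\chi^{-N}\leq-\frac N{4t_0}\chi^{-N}.$$
Take $0\leq\zeta\in C_0^\infty(Q)$ equal to $1$ near $Q'$, and put
$$\Gamma_0(x)=\int_{E_-}\zeta(y)\,|x-y|^{-N-mn}\,dy,\qquad x\in G.$$
For small $r$, \eqref{eqCusp} provides a ball of radius $c_0r^m$ in $E_-\cap B(x,3r)$. Hence $\Gamma_0\geq c_1r^{-N}$ on $G$.

Clearly $|\nabla\Gamma_0|\leq C\Gamma_0/r$. We integrate by parts in $y$, noting that the terms containing $\nabla\zeta$ are bounded. Since $\partial_t1_{E_-}\leq0$, we get $\partial_t\Gamma_0\leq C\leq C'\Gamma_0$. If $V$ is a column of $A$, we write $V(x)=V(y)+O(|x-y|)$ under the integral and use \eqref{eqTangent}. This gives $|V\Gamma_0|\leq C\Gamma_0$ and $|V\partial_j\Gamma_0|\leq C\Gamma_0/r$. Therefore $|\cB\Gamma_0|\leq C\Gamma_0/r$, and since $f\leq Cr$ we have $(P-c)\Gamma_0\leq C_1\Gamma_0$.

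Finally, because $|A\nabla\Gamma_0|\leq C\Gamma_0$,
$$(P-c)(e^{-\lambda t}\Gamma_0)\leq(C_1-\lambda+C_\lambda f)\,e^{-\lambda t}\Gamma_0.$$
Fix $\lambda=C_1+1+N/(4t_0)$ and decrease $\delta$ so that $C_\lambda f\leq1$. We take for $\Gamma$ a large multiple of $e^{-\lambda t}\Gamma_0$.
\end{proof}

The third lemma expresses the invariance of $E_+$ under $\partial_t+\vartheta\cB$ for every $\vartheta\geq0$. Inequalities of this kind are used in viability theory \cite{BPQR}, and the proof is by doubling of variables as in \cite{CIL}. Fix $\delta_0$ with $0<2\delta_0<\min(t_0,r_0)$, and let $\omega_0$ be the open $\delta_0$-neighborhood of $E_+\cap Q'$.

\begin{lemma}\label{lemDist}
Let $\sa\geq0$ be a constant matrix, $\sfb$ a constant vector and $0\leq\vartheta\leq\vartheta_0$. Then, in $\mathcal D'(\omega_0)$,
$$\sa:\nabla^2d^2+\sfb\cdot\nabla d^2\leq C\bigl(d^2+|\sa-\vartheta A|+|\sfb-\ee-\vartheta B|\bigr),$$
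where $C$ depends only on $P$ and $\vartheta_0$.
\end{lemma}

\begin{proof}
The function $d^2-|x|^2$ is concave, so the singular part of $\sa:\nabla^2d^2$ is nonpositive. By Alexandrov's theorem it suffices to prove the inequality at points $x\in\omega_0$ where $d^2$ has a second order Taylor expansion. Let $y\in Q$ be a point of $E_+$ nearest to $x$. Since $y+\tau\ee\in E_+$ for small $\tau>0$, we have $\partial_td^2(x)\leq0$.

Let $\varphi(\xi)$ be the second order Taylor polynomial of $d^2$ at $x$, minus $\epsilon|\xi-x|^2$ with $\epsilon>0$. The function
$$\Theta(\xi,\eta)=\varphi(\xi)-|\xi-\eta|^2-|\eta-y|^4$$
has a strict local maximum on $\R^n\times E_+$ at $(x,y)$. As $y$ is a limit of points where $f>0$, the function $\Theta+\varrho\log f(\eta)$ has local maximum points $(\xi_\varrho,\eta_\varrho)$, with $f(\eta_\varrho)>0$, which tend to $(x,y)$ as $\varrho\downarrow0$. At such a point apply to it the operator
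$$\sum_{l=1}^n\Bigl(\sqrt\sa\,e_l\cdot\nabla_\xi+\sqrt{\vartheta A(\eta_\varrho)}\,e_l\cdot\nabla_\eta\Bigr)^2+(\sfb-\ee)\cdot\nabla_\xi+\vartheta B(\eta_\varrho)\cdot\nabla_\eta,$$
where $(e_l)$ is the standard basis. The result is nonpositive. The logarithm contributes $\varrho\vartheta\,\cB\log f=O(\varrho)$. Letting $\varrho\to0$ and then $\epsilon\to0$, we find at $x$
$$\sa:\nabla^2d^2+(\sfb-\ee)\cdot\nabla d^2\leq2\bigl|\sqrt\sa-\sqrt{\vartheta A(y)}\bigr|^2+2\langle\sfb-\ee-\vartheta B(y),x-y\rangle,$$
with the Hilbert--Schmidt norm. Now $|\sqrt\sa-\sqrt{\vartheta A(x)}|^2\leq C|\sa-\vartheta A(x)|$. Also, the square root of a nonnegative $C^2$ matrix is locally Lipschitz \cite[Theorem 5.2.3]{SV}. Since $|x-y|=d(x)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propKey}]
Fix $k\geq2m+1$, and put $\nu=2k+2$ and $\mu=3\nu$. Let $\cP$ be the vector space of polynomial curves
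$$\gamma(s)=p_0+p_1s+\dots+p_\mu s^\mu,\qquad p_j\in\R^n.$$
Fix $0<s_0\leq1/2$ with $4s_0<\delta_0$. For $\gamma\in\cP$ with $p_0\in G$, and for $0\leq j\leq k$, define
$$U_j(\gamma)=\frac{d^j}{ds^j}u(\gamma(s))\Bigl|_{s=0},\qquad W(\gamma)=1+\sum_{i=1}^\mu|p_i|^\nu+\int_{-s_0}^{s_0}\frac{d(\gamma(s))^2}{s^\mu}\,ds.$$
The integrand vanishes near $s=0$, locally uniformly in $\gamma$, so $W$ is finite and continuous. With $|p|=\max_{i\geq1}|p_i|$, Lemma \ref{lemInterior} gives
\begin{equation}\label{eqCrude}
|U_j(\gamma)|\leq C\,r(p_0)^{-N_k}(1+|p|)^{-1}W(\gamma)^{1/2}.
\end{equation}
Let $N>2N_k$ be a large number, to be fixed below. Let $w$ and $\delta$ be as in Lemma \ref{lemWeight}, with $\delta$ so small that $r\geq\delta\chi$ on $G\cap\{t=t_0\}$. We shall bound
$$H=\sup\Bigl\{\frac{|U_j(\gamma)|}{\sqrt{W(\gamma)\,w(p_0)}};\ 0\leq j\leq k,\ \gamma\in\cP,\ p_0\in G\Bigr\}$$
independently of $\varepsilon$. We may assume $H>0$. By \eqref{eqCrude} the quotient tends to $0$ as $|p|\to\infty$, $r(p_0)\to0$ or $\chi(p_0)\to0$. So the supremum is attained, for some $j$, at a curve $\gamma_*$ with base point $x_*=\gamma_*(0)$.

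If $r(x_*)\geq\delta\chi(x_*)$, then \eqref{eqCrude} and $w\geq\chi^{-N}$ bound $H$ independently of $\varepsilon$. Assume therefore that $r(x_*)<\delta\chi(x_*)$, so that $x_*$ is an interior point of $G$. In the next three steps, $C_k$ and the constants in the symbols $O(\cdot)$ do not depend on $N$, $\varepsilon$ or $\gamma_*$, unless we say otherwise.

\textit{Step 1: the size of $\gamma_*$.} Let $\tilde\gamma(s)=\gamma_*(s/2)$. Then
$$|U_j(\tilde\gamma)|\geq2^{-k}|U_j(\gamma_*)|,\qquad W(\tilde\gamma)\leq1+2^{-\nu}W(\gamma_*).$$
Maximality gives $4^{-k}W(\gamma_*)\leq W(\tilde\gamma)$, whence $W(\gamma_*)\leq2^\nu$. So the coefficients $p_1,\ldots,p_\mu$ of $\gamma_*$ have length at most $2$. For $|s|\leq s_0$ it follows that $\gamma_*(s)\in\omega_0$ and $|\gamma_*'(s)|\leq8$.

Let $D=d(\gamma_*(s))\leq8|s|$. Then $d\circ\gamma_*\geq D/2$ on an interval of length $D/16$ between $0$ and $s$. Thus $D^3s^{-\mu}\leq64\,W(\gamma_*)$, so that $D\leq C_ks^\nu$. Since $f\geq0$ on $E_+$,
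\begin{equation}\label{eqAlmost}
f(\gamma_*(s))\geq-C_ks^\nu,\qquad|s|\leq s_0.
\end{equation}

\textit{Step 2: an operator on $\cP$.} Define three polynomials in $s$, using Taylor polynomials at $s=0$:
\begin{itemize}
\item $\vartheta(s)$ is the Taylor polynomial of $f\circ\gamma_*$ of degree $\nu-1$, plus $C_k's^\nu$;
\item $\hat A(s)$ is the Taylor polynomial of $A\circ\gamma_*$ of degree $\mu-1$, plus $C_k's^\mu I$;
\item $\sfb(s)$ is the Taylor polynomial of $\ee+\vartheta\,B\circ\gamma_*$ of degree $\mu-1$.
\end{itemize}
If $C_k'$ is large, then $\vartheta\geq0$ and $\hat A\geq0$ on all of $\R$. For $|s|\leq s_0$ this follows from Taylor's formula, \eqref{eqAlmost} and $A\geq0$. For $|s|\geq s_0$ the added term dominates. Put $\sa=\vartheta\hat A$. For $|s|\leq s_0$ we have
\begin{equation}\label{eqMatch}
\vartheta-f\circ\gamma_*=O(s^\nu),\qquad|\sa-\vartheta A\circ\gamma_*|+|\sfb-\ee-\vartheta B\circ\gamma_*|=O(s^\mu).
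\end{equation}

A real symmetric matrix polynomial in one variable which is nonnegative on $\R$ is a finite sum $\sum_l\sigma_l\sigma_l^T$, where the $\sigma_l$ are real vector polynomials of at most half its degree \cite{J,CLR}. We apply this to $\sa$, which has degree at most $4\nu$, and obtain $\sigma_l\in\cP$. Since $\sum_l|\sigma_l(s)|^2=\tr\sa(s)$, we have $\sum_l\|\sigma_l\|^2\leq C_k$ for any fixed norm on $\cP$. Denote by $\partial_\sigma$ the derivative on $\cP$ in the direction $\sigma$, and set
$$\LL=\sum_l\partial_{\sigma_l}^2+\partial_{\sfb}.$$
This is a degenerate elliptic operator on $\cP$ with constant coefficients. For a function or distribution $\Phi$ on $\R^n$ and for fixed $s$,
\begin{equation}\label{eqLift}
\LL\bigl[\Phi(\gamma(s))\bigr]=\bigl(\sa(s):\nabla^2\Phi+\sfb(s)\cdot\nabla\Phi\bigr)(\gamma(s)).
\end{equation}

\textit{Step 3: the maximum principle.} Put $U_*=|U_j(\gamma_*)|$. By maximality, $|U_i(\gamma_*)|\leq U_*$ for all $i\leq k$. Take $\Phi=u$ in \eqref{eqLift}. By \eqref{eqNormal} and \eqref{eqMatch}, at $\gamma=\gamma_*$ the right-hand side has the same derivatives at $s=0$ as $(g-cu)\circ\gamma_*$, up to order $\nu-1\geq k$. Hence
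\begin{equation}\label{eqLU}
|\LL U_j(\gamma_*)|=\Bigl|\frac{d^j}{ds^j}(g-cu)(\gamma_*(s))\bigl|_{s=0}\Bigr|\leq C_k(1+U_*).
\end{equation}
Taking $\Phi=w$ and $s=0$, and using Lemma \ref{lemWeight}, we get
\begin{equation}\label{eqLw}
\LL[w(p_0)](\gamma_*)=(P-c)w(x_*)\leq-\frac N{4t_0}w(x_*).
\end{equation}

For $\gamma$ near $\gamma_*$ the integral in $W$ extends only over a set $s_*\leq|s|\leq s_0$, where $s_*>0$ depends on $\gamma_*$. By \eqref{eqLift} and Lemma \ref{lemDist}, near $\gamma_*$ we have $\LL W\leq\Psi$ in the sense of distributions, where $\Psi$ is the continuous function
\begin{multline*}
\Psi(\gamma)=C_k+C_k\int_{s_*\leq|s|\leq s_0}\Bigl(d(\gamma(s))^2+|\sa(s)-\vartheta(s)A(\gamma(s))|\\
+|\sfb(s)-\ee-\vartheta(s)B(\gamma(s))|\Bigr)\frac{ds}{s^\mu}.
\end{multline*}
By Step 1 and \eqref{eqMatch}, $\Psi(\gamma_*)\leq C_k$ after enlarging $C_k$, and this bound does not depend on $s_*$.

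Choose $z\in\mathbb C$ with $|z|=1$ and $zU_j(\gamma_*)=U_*$. By the definition of $H$ and the inequality between the arithmetic and geometric means,
$$F(\gamma)=\re\bigl(zU_j(\gamma)\bigr)-\frac{U_*}2\Bigl(\frac{W(\gamma)}{W(\gamma_*)}+\frac{w(p_0)}{w(x_*)}\Bigr)\leq0,\qquad F(\gamma_*)=0.$$
If a continuous function $F$ has a local maximum at $\gamma_*$, and $\LL F\geq\Psi_1$ near $\gamma_*$ with $\Psi_1$ continuous, then $\Psi_1(\gamma_*)\leq0$. One sees this by mollifying $F-\|\gamma-\gamma_*\|^4$, with a Euclidean norm. In our case \eqref{eqLU}, \eqref{eqLw} and $W\geq1$ give
$$0\geq-C_k(1+U_*)-\frac{U_*}2C_k+\frac{U_*}2\,\frac N{4t_0}.$$
We now fix $N>2N_k$ with $N\geq20t_0C_k$. Then $U_*\leq1$, and so $H\leq(2t_0)^{N/2}$.

\textit{Step 4: conclusion.} In both cases $H$ is bounded independently of $\varepsilon$. Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{eqCurves}
|U_j(\gamma)|\leq C\,\chi(p_0)^{-N/2}W(\gamma)^{1/2},\qquad j\leq k,\quad p_0\in G.
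\end{equation}
Let $x\in G$ with $\chi(x)>t_0/4$, let $|v|\leq1$, and take $\gamma(s)=x+s^2\ee+s^{2m+1}v$. By \eqref{eqCusp}, $\gamma(s)\in E_+$ for $s$ in a fixed neighborhood of $0$, so $W(\gamma)$ is bounded. Hence
$$\frac{U_j(\gamma)}{j!}=\sum_{2i+(2m+1)|\alpha|=j}\frac{\partial_t^i\partial^\alpha u(x)}{i!\,\alpha!}\,v^\alpha$$
is bounded uniformly in $x$ and $v$. Each coefficient of this polynomial in $v$ is therefore bounded. Taking $j=(2m+1)|\alpha|$, we bound $\partial^\alpha u$ on $G\cap\{\chi>t_0/4\}$. This set does not depend on $k$, which was arbitrary, and it contains all points of $E_+\setminus S$ near $0$.
\end{proof}

To pass from the two sides to a full neighborhood, we must exclude distributions carried by $S$.

\begin{lemma}\label{lemLayer}
Let $v$ be a distribution on an open subset of $Q$, supported in $\{f=0\}$. If $Pv$ is a measure, then $v=0$.
\end{lemma}

\begin{proof}
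Suppose that $F=\operatorname{supp}v$ is not empty. Among the submanifolds that contain $F$ near some point of $F$, choose one, $M$, of least dimension, and work near that point. By minimality, a smooth function on $M$ which vanishes on $F$ has zero differential on $F$. By iteration it is flat on $F$, so it annihilates every distribution on $M$ supported in $F$. This applies to $f|_M$.

If $X_0$ were tangent to $M$ at all points of $F$, it would preserve the ideal of functions vanishing on $F$. This contradicts $X_0^mf\neq0$. So $X_0$ is not tangent to $M$ at some $z\in F$. In coordinates $(\xi,y)$ near $z$ with $M=\{y=0\}$, write
$$v=\sum_{|\alpha|\leq l}v_\alpha(\xi)\otimes\partial_y^\alpha\delta(y),$$
where $q(\eta)=\sum_{|\alpha|=l}v_\alpha\eta^\alpha$ does not vanish in any neighborhood of $z$. On $M$ put
$$\ell(\eta)=\sum_i(X_0y_i)\eta_i,\quad A_M(\eta)=\sum_{i,j}\langle A\nabla y_i,\nabla y_j\rangle\eta_i\eta_j,\quad\partial_f=\sum_i(\partial_{y_i}f)\,\partial_{\eta_i}.$$
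Multiplication by $y_i$ acts on the polynomials in $\eta$ as $-\partial_{\eta_i}$, and $f|_M$ acts as zero. So the part of $Pv$ of transversal order $l+1$ is $\ell q-\partial_f(A_Mq)$. It vanishes, because $Pv$ is a measure supported in $M$.

At $z$ the covector $df$ is conormal to $M$ and $A\nabla f=0$, so $\partial_fA_M=0$. Moreover $\ell\neq0$. The map $q\mapsto\ell q-A_M\partial_fq$ on homogeneous polynomials of degree $l$ is then injective at $z$. This is clear if $\partial_f=0$. Otherwise we may assume $\partial_f=\partial_{\eta_1}$, and for $q\neq0$ the degree of $\ell q$ in $\eta_1$ exceeds that of $A_M\partial_fq$. Hence $q\mapsto\ell q-\partial_f(A_Mq)$ has a smooth left inverse near $z$. So $q=0$ near $z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSmooth}]
By \eqref{eqCusp}, two points $x,y\in E_\pm\setminus S$ near $0$ are joined in $\omega\cap E_\pm\setminus S$ by a path of length at most $C|x-y|^{1/m}$. The path moves in the direction $\pm\ee$, then parallel to $y-x$, and then back. By Proposition \ref{propKey}, Taylor's formula along this path holds to every order $l$ with a remainder $O(|x-y|^{(l+1)/m})$, for $u$ and for each of its derivatives. So the derivatives of $u$ extend to a $C^\infty$ Whitney field on $E_\pm$ near $0$. Whitney's extension theorem gives smooth functions $u_\pm$ near $0$ which equal $u$ in $E_\pm\setminus S$.

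The distribution $v=u-u_+1_{E_+}-u_-1_{E_-}$ is supported in $S$. Put $u_0=u_+-u_-$. By \eqref{eqNormal} and \eqref{eqTangent},
$$Pv=-u_0\,\partial_t1_{E_+},$$
and $\partial_t1_{E_+}$ is a positive measure with support $S$. Lemma \ref{lemLayer} gives $v=0$, and then $u_0=0$ on $S$. Also $Pu_0$ is flat on $S$, since $Pu_\pm=g$ in $E_\pm$.

It remains to show that $u_0$ is flat on $S$. Otherwise, let $l\geq1$ be the least integer such that $\nabla^lu_0\neq0$ at some point of $S$. The real or imaginary part $\phi$ of some derivative of $u_0$ of order $l-1$ vanishes on $S$ and has $d\phi\neq0$ at that point. Since $S$ is a continuous graph, it coincides nearby with the smooth hypersurface $\{\phi=0\}$, and $u_0=\phi^lu_1$ with $u_1$ smooth and nonzero. As $S$ contains no segment parallel to $\ee$, there are points of this piece of $S$ where $\partial_t\phi\neq0$. By \eqref{eqTangent}, $A\nabla\phi=0$ on $S$. Since $f=O(\phi)$, it follows that $f\cB u_0=O(\phi^l)$, and so
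$$Pu_0=l\phi^{l-1}u_1\,\partial_t\phi+O(\phi^l).$$
This is not flat on $S$, a contradiction. Hence $u$ is smooth near $0$.
\end{proof}

\section{Examples of hypoelliptic operators}\label{secExH}

\subsection{Example 1.} Let $A(t,x)\geq0$ be any smooth matrix, and let
$$P=\partial_t+t\,\dv_x(A\nabla_x\,\cdot\,).$$
Then (HS1) holds with $f=t$ and $Z=0$, and (HS2) is clear. So $P$ is hypoelliptic whenever the bracket condition holds. Kannai's operator is the case $A=I$.

\subsection{Example 2.} Let $f(t,x')$ be smooth. Assume that each of its zeros has finite order in $t$, and that it never changes sign from $+$ to $-$ as $t$ increases. Let
$$P=\dv(f^3\nabla\,\cdot\,)+\partial_t,$$
where $\nabla$ acts in all the variables. Then (HS1) holds with $A=f^2I$ and $Z=f\nabla f$. The commutators $(\partial_t^jf^3)\partial_i$ give (HS3), so $P$ is hypoelliptic.

For $f=t^3-y^2$ the set $S$ has a cusp. For $f=t^3-y^4t+y^5$, $|y|<1$, it is the graph of a function asymptotic to $-y^{5/3}$. In the second case $f$ cannot be made monotone in $t$ by a smooth positive factor. Indeed, at $t=0$ we have $\partial_tf+\kappa f=-y^4+\kappa y^5$, which is negative for small $y\neq0$ if $\kappa$ is bounded.

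\section{The analytic case}\label{secAn}

We now suppose that $a$, $X_0$ and $c$ are real analytic ($c$ may still take complex values). With the notation of Definition \ref{defS}, we consider the following conditions.
\begin{itemize}
\item[(HA1)] For each $x\in\Omega$, either $a(x)\geq0$ or $a(x)\leq0$.
\item[(HA2)] Near each regular point of $S$, $\langle a\nabla\phi,\nabla\phi\rangle=O(\phi^2)$.
\item[(HA3)] At each regular point of $S$, $X_0\phi\geq0$.
\item[(HA4)] The bracket condition holds.
\end{itemize}

\begin{remark}
Since $a=O(\phi)$, conditions (HA2) and (HA3) do not depend on the choice of $\phi$. If $S=\emptyset$ they are void, and the next theorem is that of \cite{D,OR}.
\end{remark}

\begin{theorem}\label{thmAn}
Let $P$ be an operator of the form \eqref{eqP} with analytic coefficients in $\Omega\subset\R^n$, $n\geq2$, and suppose that no point is totally degenerate. Then $P$ is hypoelliptic in $\Omega$ if and only if (HA1), (HA2), (HA3) and (HA4) hold.
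\end{theorem}

In particular, the hypoellipticity of $P$ does not depend on $c$. We prepare the proof with a factorization lemma and a Carleman estimate.

\begin{lemma}\label{lemFactor}
If (HA1) and (HA2) hold, then (HS1) holds near each $x_0\in\Omega$, with $f$ and $A$ analytic. If (HA3) also holds, then so does (HS2) near $x_0$.
\end{lemma}

\begin{proof}
If $a\equiv0$ near $x_0$, take $f=1$ and $A=0$. Assume that this is not the case. Call a closed set \textit{thin} if its $(n-1)$-dimensional Hausdorff measure is zero. A thin set does not disconnect a ball. The ring of real analytic germs at $x_0$ is factorial, and germs without a common factor have a thin set of common zeros.

Write $a=\varphi A_0$, where the entries of $A_0$ have no common factor. By continuity $A_0$ is semidefinite at each point, so $\tr A_0$ vanishes only on a thin set. Thus $A_0$ has a fixed sign near $x_0$. Let $f$ be the product of the distinct irreducible factors $f_i$ of $\varphi$ which occur to an odd power and take both signs in every neighborhood of $x_0$. After changing the sign of $f$ if necessary, $a=fA$ with $A\geq0$.

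Since $f$ has no multiple factor, $\Sigma=\{f=0,\ df=0\}$ is thin. The points of $S'=\{f=0\}\setminus\Sigma$ are regular points of $S$, at which we may take $\phi=f$. An analytic germ $\psi$ which vanishes on $S'$ is divisible by $f$. Indeed, if $f_i$ did not divide $\psi$, then $\{f_i=0\}\subset\Sigma\cup\{f_i=\psi=0\}$ would be thin, and $f_i$ could not change sign.

By (HA2), $\langle A\nabla f,\nabla f\rangle=0$ on $S'$. As $A\geq0$, we get $A\nabla f=0$ on $S'$, and so $A\nabla f=fZ$. Next, $f\,Zf=\langle A\nabla f,\nabla f\rangle\geq0$. Hence $Zf=0$ on $S'$, and $Zf=hf$. This proves (HS1).

Suppose that an integral curve of $X_0$ passes from $\{f>0\}$ to $\{f<0\}$. Then so do all nearby curves. Almost all of them miss the thin set $\Sigma$ and, by Sard's theorem, meet $S'$ transversally. On such a curve there is a point of $S'$ where $X_0f<0$, contrary to (HA3).
\end{proof}

\begin{proposition}\label{propCarleman}
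Assume (HA1), and let $x_0$ be a regular point of $S$ with $X_0\phi(x_0)<0$. Then there are a neighborhood $\omega$ of $x_0$ and $C>0$ such that, with $\omega_\pm=\omega\cap\{\pm\phi>0\}$,
$$\|v\|_{L^2(S)}\leq C\|{}^tPv\|_{L^2(\omega_\pm)},\qquad v\in C_0^\infty(\omega).$$
\end{proposition}

\begin{proof}
We have ${}^tP=\dv(a\nabla\,\cdot\,)-X_0+c-\dv X_0$, and $-X_0\phi\geq c_0>0$ near $x_0$. We integrate by parts, using that $a=0$ on $S$ and $\pm a\geq0$ in $\omega_\pm$. After applying the Cauchy--Schwarz inequality for the form $\pm a$, we obtain for $\lambda>0$
\begin{multline*}
\mp\re\int_{\omega_\pm}e^{2\lambda|\phi|}\,({}^tPv)\,\bar v\,dx\geq\frac{c_0}2\int_S\frac{|v|^2}{|\nabla\phi|}\,dS\\
+\int_{\omega_\pm}\bigl(\lambda c_0-C_1-\lambda^2|\langle a\nabla\phi,\nabla\phi\rangle|\bigr)e^{2\lambda|\phi|}|v|^2\,dx,
\end{multline*}
where $C_1$ does not depend on $\lambda$. Fix $\lambda$ with $\lambda c_0\geq C_1+2$. Since $a(x_0)=0$, we can shrink $\omega$ so that $\lambda^2|\langle a\nabla\phi,\nabla\phi\rangle|\leq1$. Then
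$$\|v\|^2_{L^2(S)}+\|v\|^2_{L^2(\omega_\pm)}\leq C\|{}^tPv\|_{L^2(\omega_\pm)}\|v\|_{L^2(\omega_\pm)},$$
and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmAn}]
The conditions are sufficient by Lemma \ref{lemFactor} and Theorem \ref{thmSmooth}. Conversely, let $P$ be hypoelliptic. Then (HA1) holds by \cite[Corollary 2.2]{H1}. We show that if one of the other conditions fails, there is a nonsmooth $u$ with $Pu$ smooth.

\textit{Necessity of (HA2).} This is an instance of the nonhypoellipticity of Fuchsian operators \cite{HZ}. If (HA2) fails, then $\langle a\nabla\phi,\nabla\phi\rangle/\phi\neq0$ at some regular point of $S$. Take coordinates $(\xi,y)$ there with $y=\phi$. After division by a nonvanishing function,
$$P=I+R,\qquad I=y\partial_y^2+\beta(\xi)\partial_y.$$
Here $\beta$ is real, and $R$ is a combination with smooth coefficients of $y\partial_y\partial_{\xi_i}$, $y\partial_{\xi_i}\partial_{\xi_j}$, $y\partial_y$, $\partial_{\xi_i}$ and $1$.

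Let $Y_\mu=y_+^\mu/\Gamma(\mu+1)$, with Euler's function $\Gamma$. This is an entire family of nonzero homogeneous distributions, with $\partial_yY_\mu=Y_{\mu-1}$ and $yY_\mu=(\mu+1)Y_{\mu+1}$. Put $\lambda(\xi)=1-\beta(\xi)$ and $Y_{j,l}=(\partial_\mu^lY_\mu)|_{\mu=\lambda(\xi)+j}$. Let $\cF_j$ be the module over the smooth functions generated by the $Y_{i,l}$ with $i\geq j$ and $l\geq0$. Then
$$y\cF_j\subset\cF_{j+1},\qquad R\cF_j\subset\cF_j,\qquad IY_{j,l}=jY_{j-1,l}+lY_{j-1,l-1}.$$
So $PY_{0,0}\in\cF_0$. For $j\geq1$, induction on $l$ shows that $I$ maps $\cF_j$ onto $\cF_{j-1}/\cF_j$. We can thus find $u_j\in\cF_j$ with $P(Y_{0,0}+u_1+\dots+u_j)\in\cF_j$ for all $j$.

For a fixed $j_0$ and all large $j$, the elements of $\cF_j$ are of class $C^{j-j_0}$, and they vanish for $y<0$. Let $\kappa\in C_0^\infty(\R)$ equal $1$ near $0$. If $\varepsilon_j\to0$ fast enough, then as in Borel's lemma
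$$u=Y_{0,0}+\sum_{j\geq1}\kappa(y/\varepsilon_j)u_j$$
satisfies $Pu\in C^\infty$. For fixed $\xi$ we have $\varepsilon^{-\lambda(\xi)}u(\xi,\varepsilon y)\to Y_{\lambda(\xi)}\neq0$ as $\varepsilon\downarrow0$. Since $u=0$ for $y<0$, it cannot be smooth.

\textit{Necessity of (HA3).} Suppose that $X_0\phi(x_0)<0$ at a regular point of $S$, and let $\omega$ be as in Proposition \ref{propCarleman}. Since $n\geq2$, there is $\psi\in L^2(S\cap\omega)$ which is not smooth. By the proposition and the Hahn--Banach theorem there are $u_\pm\in L^2(\omega)$, vanishing outside $\omega_\pm$, such that $Pu_\pm=\psi\,dS$. Then $u=u_+-u_-$ solves $Pu=0$. If $u$ were smooth, then, because $a=0$ on $S$,
$$\psi\,dS=P(u1_{\omega_+})=u\,\frac{X_0\phi}{|\nabla\phi|}\,dS,$$
and $\psi$ would be smooth.

\textit{Necessity of (HA4).} We argue as in \cite{D,OR}. We already know (HA1) and (HA2), so Lemma \ref{lemFactor} gives (HS1) locally. Suppose that the bracket condition fails at $x_0$. By Nagano's theorem \cite{N}, there is an analytic submanifold $M$ through $x_0$, of dimension less than $n$, whose tangent spaces are spanned by $X_0,\ldots,X_n$ and their commutators. Its dimension is positive, since $x_0$ is not totally degenerate. Write locally $M=\{y=0\}$, where the $y_i$ are part of a system of coordinates.

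We claim that if a smooth real function $\psi$ vanishes on $M$, then so does ${}^tP\psi$. Both $X_0\psi$ and the field $V=a\nabla\psi$ vanish on $M$, so we only need to check $\dv V$. It vanishes where $f=0$, because $\dv V=f(\dv(A\nabla\psi)+Z\psi)$. Near a point of $M$ where $f\neq0$ the matrix $a$ has a fixed sign. So $\langle a\nabla\psi,\nabla\psi\rangle$ and $\langle a\nabla y_i,\nabla y_i\rangle$, which vanish on $M$, are $O(|y|^2)$. By the Cauchy--Schwarz inequality $Vy_i=O(|y|^2)$. Since $V=0$ on $M$, this gives $\dv V=0$ on $M$, and the claim is proved.

Thus $({}^tP\psi)|_M=P_M(\psi|_M)$ for all $\psi$, where $P_M$ is an analytic differential operator on $M$. If $a\neq0$ at some point of $M$, then $P_M$ has order two there. Otherwise $\sum_i\partial_ia^{ij}=0$ on $M$: this follows from (HS1) where $f=0$, and from the fixed sign of $a$ where $f\neq0$. In that case $P_M$ has order one, with principal part $-X_0\neq0$. In both cases the Cauchy--Kovalevskaya theorem gives a nonzero analytic solution of ${}^tP_Mv=0$ on an open subset of $M$. The measure $u=v\,dM$ then solves $Pu=0$ in an open subset of $\Omega$, and it is not smooth.
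\end{proof}

\section{Examples of nonhypoelliptic operators}\label{secExN}

\subsection{Example 1.} Each of the following operators in $\R^2$ violates exactly one of (HA2), (HA3) and (HA4), in this order:
$$\partial_t+\partial_y\bigl((t-y)\partial_y\,\cdot\,\bigr),\qquad\partial_t-t\partial_y^2,\qquad\partial_t+\partial_y\bigl(y^3\partial_y\,\cdot\,\bigr).$$
So none of them is hypoelliptic. The first becomes hypoelliptic if $t-y$ is replaced by $(t-y)^3$.

\subsection{Example 2.} In $\R^{n-1}_x\times\R_z$ let
$$P=z\Delta_x+\partial_{x_1}+\rho(x)\partial_z,$$
with $\rho$ real and analytic. Here $S=\{z=0\}$, conditions (HA1) and (HA2) hold, and (HA3) means that $\rho\geq0$.

If $\rho$ vanishes on a line parallel to the $x_1$-axis, then $z$ vanishes on an integral curve of $X_0$. So (HA4) fails, by the argument leading to \eqref{eqType}. If $\rho$ vanishes on no such line, each integral curve of $X_0$ contains a point where $z\rho\neq0$. There the fields $X_0,\ldots,X_n$ span $\R^n$. The rank of an analytic Lie algebra is constant along such curves \cite{N}, so (HA4) holds.

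Hence $P$ fails to be hypoelliptic exactly when $\rho$ is negative somewhere or vanishes on a line parallel to the $x_1$-axis.

\begin{remark}
Theorem \ref{thmAn} says nothing about the sufficiency of any condition at totally degenerate points. The operators $P=1$ and $P=0$ show that there the answer depends on $c$.
\end{remark}

\end{document}
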